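\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\cyl}{\mathrm{cyl}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\tr}{tr}
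\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}

\title[Algebraicity of holomorphic isomonodromic deformations]{Algebraicity and absoluteness of holomorphic isomonodromic deformations of Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\to S$ be a smooth projective family. Keeping the monodromy of a Higgs bundle on one fiber fixed gives a real-analytic section of the relative Dolbeault moduli space. Hu, Sun, Yang and Zuo identified non-abelian Noether--Lefschetz loci with loci on which such a section is holomorphic.

We prove that holomorphicity along algebraic subvarieties of $S$ is an algebraic property of the Higgs bundle. The Higgs bundles whose isomonodromic deformation is holomorphic along the fibers of a smooth morphism $S\to P$ form a closed algebraic subvariety of the relative Dolbeault moduli space, defined over any field of definition of $X\to S\to P$. More generally, the Zariski closure of any union of such holomorphic deformations is again a union of them. The rank and the relative dimension are arbitrary, and no integrality or finiteness of monodromy orbits is assumed. It follows that holomorphicity, and the property of remaining a variation of Hodge structure along an algebraic subvariety, are preserved by all automorphisms of $\C$. The main tool is an algebraic approximation of the minimum of the Donaldson functional, obtained by applying Tate's limit argument to tensor powers.
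\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f:X\to S$ be a smooth projective morphism with connected fibers over a smooth variety. Let $M=M_{\Dol}(X/S)$ be the relative moduli space of polystable Higgs bundles of a fixed rank with vanishing rational Chern classes. By non-abelian Hodge theory, $M$ is locally over $S$ homeomorphic to the product of $S$ with the character variety of a fiber \cite{Sim92}, \cite[Theorem 7.18]{Sim94}. Through each $x\in M$ there is therefore a multivalued section $\sigma_x$ of $M\to S$ with constant monodromy, the \emph{isomonodromic deformation} of $x$. In general it is not holomorphic.

Hu, Sun, Yang and Zuo \cite{HSYZ} studied the subvarieties of $S$ along which $\sigma_x$ is holomorphic. Answering a question of Esnault and Kerz, they showed that if $x$ comes from a polarized complex variation of Hodge structure ($\C$-VHS), these are exactly the subvarieties of its non-abelian Noether--Lefschetz locus. For general $x$ they asked how holomorphicity can be characterized and what rigidity it imposes \cite[Questions 1.1 and 1.2]{HSYZ}. Their first obstruction to holomorphicity is algebraic, but the higher ones involve the harmonic metric. This leads to the following problem.

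\begin{question}\label{q_main}
Is the holomorphicity of $\sigma_x$ along an algebraic subvariety of $S$ an algebraic property of the Higgs bundle $x$?
\end{question}

We show that it is, uniformly in algebraic families of subvarieties and over the field of definition.

\subsection{Algebraicity of the holomorphicity locus}
Suppose that $f$ is defined over a subfield $k\subset\C$. Let $g:S\to P$ be a smooth morphism of smooth $k$-varieties. The basic case is $P=\operatorname{Spec}k$. The \emph{leaf} through a point $x\in M(\C)$ over $s\in S(\C)$ is the image under $\sigma_x$ of the connected component through $s$ of the fiber of $g$. A subset of $M(\C)$ is \emph{saturated} if it is a union of leaves. Put
\[
\Hol:=\{x\in M(\C)\mid \sigma_x\text{ is holomorphic along the fiber of }g\}.
\]
For strictly polystable $x$, the condition is imposed on each stable summand; compare the appendix of \cite{HShZ}.

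\begin{thm}\label{thm_main}
Let $A\subset\Hol$ be saturated. Then the Zariski closure of $A$ over $k$ is saturated and is contained in $\Hol$. In particular, $\Hol$ is a closed algebraic subvariety of $M_{\Dol}(X/S)$ defined over $k$.
\end{thm}

The locus $\Hol$ contains the unitary local systems and the restrictions of harmonic bundles on the total space. It also contains every $\C$-VHS that stays a $\C$-VHS along the fiber of $g$, and it is closed under tensor products.

The theorem is special to the Dolbeault moduli space. For the universal curve of genus $\gamma\ge2$ in rank one, $\Hol$ consists of the unitary characters. These form the compact torus $U(1)^{2\gamma}$, which is not a complex subvariety of the Betti or de Rham moduli space. The same example shows that individual leaves need not be algebraic, and that they need not form a holomorphic foliation of $\Hol$.

\subsection{Galois conjugation and non-abelian Noether--Lefschetz loci}
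An automorphism $\tau$ of $\C$ carries a Higgs bundle $x$ on $X_s$ to a Higgs bundle $x^\tau$ on $X_s^\tau$. It does not act on harmonic metrics, and it may change the topology of the family.

\begin{thm}[Absoluteness]\label{thm_abs}
Let $U\subset S$ be a smooth connected algebraic subvariety, let $x$ be a point of $M$ over $U$, and let $\tau\in\operatorname{Aut}(\C)$. Then $\sigma_x$ is holomorphic along $U$ if and only if $\sigma_{x^\tau}$ is holomorphic along $U^\tau$. In particular, if $U$ lies in the non-abelian Noether--Lefschetz locus of a $\C$-VHS $x$, then $U^\tau$ lies in that of $x^\tau$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm_abs} via Theorem~\ref{thm_main}]
Spread $X_U\to U$ out to smooth morphisms $\mathcal X\to\mathcal U\to P$ over $\Q$. Then $x$ and $x^\tau$ are conjugate complex points of $M_{\Dol}(\mathcal X/\mathcal U)$, in which $\Hol$ is defined over $\Q$. For the last assertion, the $\C$-VHS are the fixed points of the algebraic $\Gm$-action. A fixed point remains fixed along its leaf exactly when it lies in $\Hol$, by \cite[Theorem 1.7]{HSYZ} and \cite[Theorem 12.1]{Sim97}.
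\end{proof}

Simpson \cite[Conjecture 12.3]{Sim97} conjectured a non-abelian analogue of the Cattani--Deligne--Kaplan theorem for integral local systems; see \cite{ET}. Without integrality, the Noether--Lefschetz locus of a single local system can be transcendental \cite{HZ}. Theorem~\ref{thm_main} gives an algebraicity statement that holds for all complex local systems at once.

\begin{corollary}\label{cor_NL}
The $\C$-VHS whose Noether--Lefschetz locus contains the connected fiber of $g$ through their base point form a closed $k$-subvariety of $M_{\Dol}(X/S)$, proper over $S$.
\end{corollary}

\begin{proof}
This set is $\Hol\cap M^{\Gm}$. It lies in the zero fiber of the Hitchin map, which is proper \cite[Theorem 6.11]{Sim94}.
\end{proof}

\subsection{The \texorpdfstring{$\C^*$}{C*}-action}
One step of the proof (Lemma~\ref{lem_scale}) shows that $\sigma_{\lambda x}=\lambda\sigma_x$ along the leaf, for all $x\in\Hol$ and $\lambda\in\C^*$. Letting $\lambda\to0$, we see that each of the finitely many irreducible components of a fiber of $\Hol\to S$ contains a $\C$-VHS that remains a $\C$-VHS along its leaf.

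Kerz asked whether this identity holds along every analytic subvariety on which $\sigma_x$ is holomorphic \cite[Question 1.4]{HSYZ}. Our argument is global and needs the subvariety to be algebraic. It does not settle the question for transcendental germs. We also do not claim that an individual Noether--Lefschetz locus is defined over $\bar k$.

\subsection{The method}
After reducing to families of curves, we work on a variety $T$ parametrizing an open part of the Zariski closure of $A$. The minimum of the Donaldson functional is a function $\phi$ on $T$. It is plurisubharmonic on the fibers over $P$, and its Levi form measures the variation of the monodromy. We must show that this Levi form is degenerate everywhere. If it is not, $L^2$ methods produce a function $\vartheta$ which is small at infinity compared with a large power of $e^{\phi}$. The maximum principle on the leaves should then force $\vartheta$ to vanish on $A$.

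For this to work, $\vartheta$ must be an algebraic function defined over $k$, and the $L^2$ bound must be upgraded to a pointwise bound. Both require control of $\phi$ where the curve or the Higgs bundle degenerates. Theorem~\ref{thm_approx} provides it: up to an arbitrarily small logarithmic error, a truncation of $\phi$ is the fiberwise infimum of a function defined by polynomials over $k$. The point is that replacing a harmonic metric by an algebraic one costs an error proportional to the rank. On the $n$-th tensor power of a bundle of rank $r$, the rank is $r^n$, while the Donaldson functional is multiplied by $nr^{n-1}$. The relative error is thus $O(1/n)$.

\subsection{Relation to earlier work and organization of the paper}
The non-abelian fixed part theorems of Jost--Zuo, Katzarkov--Pantev \cite{KP} and Esnault--Kerz \cite{EK} concern local systems with finite monodromy orbit. These extend to the total space after a base change, and can then be conjugated there. No such extension exists for a general point of $\Hol$. From \cite{HSYZ} we use the first-order criterion and the compatibility with the circle action. Hu, Shi and Zuo \cite{HShZ} showed that a holomorphic isomonodromic deformation lifts to a harmonic bundle on the total space over a simply connected base. For the differential geometry of the relative moduli space see \cite{CTW,Hit}. The positivity in Section~\ref{sec_potential} is a fiberwise form of the computation behind Simpson's Bogomolov--Gieseker inequality \cite{Sim88}.

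The strategy is modelled on the theory of Betti forms and canonical heights on abelian schemes, where non-degeneracy implies bigness \cite{CGHX,Gao,DGH,YZ}. Tensor powers play the role that multiplication by $n$ has in Tate's construction of the canonical height. Approximating a bundle metric by means of an $L^2$-orthonormal basis of sections is a standard device; see \cite{Wang}.

Section~\ref{sec_reduction} contains the reductions. Section~\ref{sec_potential} constructs the potential, and Section~\ref{sec_approx} proves the approximation theorem. Section~\ref{sec_proof} proves Theorem~\ref{thm_main}.

\section*{Notations}
\begin{itemize}
\item Varieties over $k$ need not be geometrically connected. A set of complex points is \emph{$k$-dense} if it lies in no proper closed $k$-subvariety. The word ``closed'', applied to a set of complex points, refers to the analytic topology.
\item We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. If $h$ is a Hermitian metric with Chern curvature $F_h$, then $\kappa_h=\frac i{2\pi}F_h$. A metric on a bundle with trivialized determinant is \emph{unimodular} if $\det h=1$.
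\item For a Higgs bundle on a compact curve, $e(\theta,h)=\frac i\pi\int\tr(\theta\wedge\theta^{*_h})\geq 0$. Its value at a harmonic metric is the \emph{energy}.
\item $\KS$ is the Kodaira--Spencer map, and $\theta_*:H^1(T_{X_s})\to\mathbb H^1(\End E,\operatorname{ad}\theta)$ is the map induced by the Higgs field.
\end{itemize}

\section{Reduction to stable Higgs bundles on curves}\label{sec_reduction}

In this section we recall the holomorphicity criteria of \cite{HSYZ} and reduce Theorem~\ref{thm_main} to Theorem~\ref{thm_curves} below.

\begin{thm}[{\cite[Proposition 1.3, Theorems 1.5 and B.1]{HSYZ}}]\label{thm_HSYZ}
Let $x$ be stable, and let $U\subset S$ be a connected complex submanifold through its base point. For $\lambda\in S^1$, the monodromy of $\lambda\sigma_x$ varies real-analytically. The following are equivalent:
\begin{enumerate}
\item[(i)] $\sigma_x$ is holomorphic along $U$;
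\item[(ii)] $\theta_*\circ\KS$ vanishes on $TU$ at every point of $\sigma_x(U)$;
\item[(iii)] $\lambda\sigma_x|_U$ is isomonodromic for one, or equivalently every, $\lambda\in S^1\setminus\{\pm1\}$.
\end{enumerate}
\end{thm}

\begin{lemma}\label{lem_closed}
A point $x$ lies in $\Hol$ if and only if $i\sigma_x$ is isomonodromic along the leaf of $x$. The set $\Hol$ is closed and saturated. The closure of a saturated set is saturated.
\end{lemma}

\begin{proof}
For stable $x$ the first assertion is Theorem~\ref{thm_HSYZ}. By real-analyticity, the condition holds along the whole leaf once it holds near $x$. If a direct sum of continuously varying irreducible local systems has constant isomorphism class, then so does each summand. This gives the polystable case. The remaining assertions follow from the local topological product structure of $M\to S$ and the continuity of $x\mapsto ix$.
\end{proof}

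For a family of curves, let $\cN$ denote a fiber product over $S$ of finitely many relative moduli spaces of stable Higgs bundles of degree zero. Leaves in $\cN$ and the subset $\Hol\subset\cN(\C)$ are defined factor by factor.

\begin{thm}\label{thm_curves}
Suppose that $k$ is countable, that $f$ is a family of curves of genus at least two, and that $g$ has relative dimension one. If $A\subset\Hol\subset\cN(\C)$ is saturated, then its Zariski closure in $\cN$ over $k$ is saturated and is contained in $\Hol$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm_main} via Theorem~\ref{thm_curves}]
Write $\overline A$ for the Zariski closure over $k$. The data and $\overline A$ are defined over a countable subfield of $k$, over which $A$ has the same Zariski closure. So we may assume that $k$ is countable. The assertion is Zariski local on $S$.

By Bertini's theorem, locally on $S$ there is a smooth family $\cC\subset X\times\PP^2$ of complete intersection curves of genus at least two, defined over $k$. By the Lefschetz theorem, $\pi_1(\cC_s)\to\pi_1(X_s)$ is surjective. Pullback is a $k$-morphism $\iota:M\to M_{\Dol}(\cC/S)$ that commutes with scaling and maps leaves onto leaves. It is a closed topological embedding, as one sees on the character varieties. Hence $\iota(\overline A)$ is constructible and closed, so it is the Zariski closure of $\iota(A)$. By Lemma~\ref{lem_closed}, $\iota^{-1}(\Hol)=\Hol$. We may therefore replace $X$ by $\cC$.

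Let $d$ be the relative dimension of $g$. The case $d=0$ is trivial. Otherwise choose, locally, an \'etale map $S\to P\times\mathbb A^d$ over $P$. Let $\mathbb L$ be the variety of affine lines in $\mathbb A^d$. A point and a direction determine a line, which gives a smooth morphism $S\times\PP^{d-1}\to P\times\mathbb L$ of relative dimension one. Suppose that the theorem holds for this morphism and the set $A\times\PP^{d-1}(\C)$. Then for $x\in\overline A$, the section $\sigma_x$ stays in $\overline A$ and $i\sigma_x$ is isomonodromic along every line through the base point of $x$. These lines fill a neighborhood in the fiber of $g$. So we may assume $d=1$.

Finally, $A$ is a finite union of images of saturated sets $A_j\subset\Hol\subset\cN_j(\C)$ under direct sum maps $\cN_j\to M$. By Theorem~\ref{thm_curves}, the union of the images of the $\overline{A_j}$ is a saturated subset of $\Hol$. It is constructible over $k$, so its closure is $\overline A$. Lemma~\ref{lem_closed} concludes the proof.
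\end{proof}

\section{A potential for the variation of the monodromy}\label{sec_potential}

In this section we attach a function to an algebraic family of Higgs bundles on curves. Where $\theta_*\circ\KS$ vanishes, it is plurisubharmonic, and its null directions are the isomonodromic ones.

\subsection{The curvature formula}

\begin{proposition}\label{prop_curv}
Let $\pi:\cC\to\Delta$ be a family of compact curves over a disc. Let $(E,\theta)$ be a holomorphic family of stable Higgs bundles of degree zero with $\theta_*\circ\KS=0$ at every point. Let $h$ be a smooth family of harmonic metrics. Then the form
\[
\omega:=-\pi_*\tr(\kappa_h\wedge\kappa_h)+dd^c e(\theta,h)
\]
is semipositive. It vanishes at a point if and only if the differential of the monodromy vanishes there. If the monodromy is constant, then so is the energy.
\end{proposition}

\begin{proof}
In local coordinates $(z,s)$, the expression $\theta=\theta_z\,dz$ defines a Higgs field on an open subset of the surface $\cC$. Two such lifts differ by $\theta(\xi)\,ds$, where $\xi$ is the Kodaira--Spencer cocycle. The obstruction to gluing them lies in $H^1(\cC,\ker\operatorname{ad}\theta)$. This group injects into
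\[
\mathbb H^1(\cC,\mathcal K)=\Gamma(\Delta,R^1\pi_*\mathcal K),\qquad
\mathcal K=[\End E\xrightarrow{\operatorname{ad}\theta}\End E\otimes\Omega^1_{\cC/\Delta}].
\]
By stability, $R^1\pi_*\mathcal K$ is locally free and commutes with base change. The obstruction is the section $\theta_*\KS(\partial_s)$, which is zero. So $\theta$ lifts to a holomorphic $\Theta\in H^0(\End E\otimes\Omega^1_\cC)$ with $\Theta\wedge\Theta=0$.

Let $\nabla$ be the Chern connection, $\Psi=\Theta+\Theta^*$ and $D=\nabla+\Psi$. We have $\tr\Psi^3=0$, and $\tr(\Psi\wedge F_h)$ is closed on the surface $\cC$. The transgression formula gives
\[
\tr F_D^2-\tr F_h^2=d\tr(\Psi\wedge\nabla\Psi)=-2\,\partial\bar\partial\tr(\Theta\wedge\Theta^*).
\]
Hence $\omega=\frac1{4\pi^2}\pi_*\tr F_D^2$. The curvature
$F_D=F_h+[\Theta,\Theta^*]+\nabla\Theta+\nabla\Theta^*$ vanishes on the fibers, and its $(1,1)$-part is skew-Hermitian. So
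\[
F_D=a\,ds\wedge d\bar z+a^*\,dz\wedge d\bar s+b\,ds\wedge dz+b^*\,d\bar s\wedge d\bar z+c\,ds\wedge d\bar s
\]
for local endomorphisms $a,b,c$, and
\[
\tr F_D^2=2(|a|^2+|b|^2)\,(i\,ds\wedge d\bar s)\wedge(i\,dz\wedge d\bar z).
\]
Thus $\omega\ge0$, with equality at $s$ exactly when $a=b=0$ on $\cC_s$.

For a real tangent vector $v$ at $s$, the form $\iota_vF_D|_{\cC_s}$ is $D$-closed and represents the derivative of the monodromy in the direction $v$. If $a=b=0$, this derivative vanishes. Conversely, $\omega(v,w)$ is a constant multiple of $\int_{\cC_s}\tr(\iota_vF_D\wedge\iota_wF_D)$, which is zero if these forms are exact. Finally, if the monodromy is constant, then $b=0$, that is, $\nabla\Theta=0$. So $\tr(\Theta\wedge\Theta^*)$ is closed, and the energy is constant.
\end{proof}

\subsection{The Donaldson functional}
We use Deligne's pairing and its metric \cite{Del}, \cite[\S1]{Zha}. For a smooth projective morphism of relative dimension $d$ and Hermitian line bundles $L_0,\dots,L_d$, this is a Hermitian line bundle $\langle L_0,\dots,L_d\rangle$ on the base. It is symmetric and multilinear, and its Chern form is the fiber integral of $c_1(L_0)\cdots c_1(L_d)$. Multiplying the squared norm of $L_0$ by $e^a$ adds $\int a\,c_1(L_1)\cdots c_1(L_d)$ to $\log\|\cdot\|^2$.

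\begin{setup}\label{setup}
Let $T$ be a smooth irreducible affine $k$-variety. Let $\pi:\cC\to T$ be a smooth family of curves of genus at least two, which extends to a stable curve $\overline\cC\to\overline T$ over a projective compactification defined over $k$. Let $E$ be a finite direct sum of algebraic families of stable Higgs bundles of degree zero, defined over $k$. Put $V=E\oplus E^\vee$, and write $\theta$ for its Higgs field and $r$ for its rank. Thus $\det V$ is trivialized and $\tr\theta=0$.

Let $\PP(V)$ be the bundle of quotient lines. We assume that the $(r+1)$-fold pairing $\langle\cO(1),\dots,\cO(1)\rangle$ for $\PP(V)\to T$ has a nowhere vanishing section $\mathbf 1$ over $k$. We fix generators $x_j$ of $k[T]$ and put
\[
\ell=\log\Big(3+\sum|x_j|^2\Big)>1.
\]
This is a strictly plurisubharmonic exhaustion function on $T(\C)$.
\end{setup}

A unimodular metric $h$ on $V_t$ induces a metric on $\cO(1)$, hence on the pairing. Define $\cD(h)=2\log\|\mathbf 1\|_h^2$. The Chern form of $\cO(1)$ is the sum of the fiberwise Fubini--Study form and $\langle\kappa_hv,v\rangle$, where $v$ is a unit vector representing the quotient line. Moreover, the average of $\langle av,v\rangle\langle bv,v\rangle$ over unit vectors $v\in\C^r$ is $(\tr a\tr b+\tr ab)/r(r+1)$. It follows that
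\begin{equation}\label{eq_don}
\dot\cD=2\int_{\cC_t}\tr(h^{-1}\dot h\,\kappa_h),\qquad
dd^c\cD(h_t)=-\pi_*\tr(\kappa_h\wedge\kappa_h).
\end{equation}
The first formula concerns a path of unimodular metrics on one fiber, and the second a smooth family of them over $T$.

By the first formula, $\cD(h)+e(\theta,h)$ is the Donaldson functional of $(V_t,\theta)$. Both terms are convex along the geodesics $\tau\mapsto he^{\tau s}$, and harmonic metrics are critical points of the sum \cite{Don,Sim88}. So harmonic metrics minimize it. For $u=\log|\lambda|^2$, put
\[
\phi(t,u)=\min_h\big(\cD(h)+e^u\,e(\theta,h)\big).
\]
The harmonic metrics of the stable summands can be chosen smoothly in $(t,\lambda)$. Hence $\phi$ is smooth, and $\partial_u\phi\ge0$ is the energy of $(V_t,\lambda\theta)$.

Let $T'\subset T(\C)$ be a complex submanifold on whose tangent bundle $\theta_*\circ\KS$ vanishes. On any disc in $T'\times\C^*$, formula \eqref{eq_don} shows that $dd^c\phi$ is the sum of the forms $\omega$ of Proposition~\ref{prop_curv} for the stable summands. So $\phi$ is plurisubharmonic on $T'\times\C^*$. Taking $T'$ to be a point shows that $\phi$ is always convex in $u$.

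\subsection{Truncation}
The function $\phi$ grows too fast when the Higgs field is large, so we truncate it. We use Simpson's estimate \cite[Lemma 2.7]{Sim92}, \cite[Proposition 2.1]{Moc}, applied on the universal cover. For a harmonic bundle of rank $r$ on a compact hyperbolic curve, whose Higgs field has eigenvalues of hyperbolic norm at most $a$, it gives
\begin{equation}\label{eq_simpson}
\sup|\theta|_{h,\hyp}\le C(r)(1+a).
\end{equation}
In particular, if $a\le1$, the energy is bounded by a constant $R_0$ depending only on $r$ and the genus. For $R>R_0$, define
\[
\phi_R(t)=\inf_{u\le0}\big(\phi(t,u)-Ru\big).
\]

\begin{lemma}\label{lem_trunc}
The function $\phi_R$ is continuous, and the infimum is attained at some $u$ with $\partial_u\phi(t,u)\le R$. If $(V_t,\theta)$ has energy at most $R$, then $\phi_R(t)=\phi(t,0)$. The restriction of $\phi_R$ to any submanifold $T'$ as above is plurisubharmonic.
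\end{lemma}

\begin{proof}
We have $\partial_u\phi\le R_0<R$ for $u\ll0$, locally uniformly in $t$. Together with convexity in $u$, this gives the first two assertions. The last is Kiselman's minimum principle \cite{Kis}, applied to the rotation-invariant plurisubharmonic function $\phi-R\log|\lambda|^2$ on $T'\times\{0<|\lambda|<1\}$.
\end{proof}

\section{Algebraic approximation of the potential}\label{sec_approx}

We keep Setup~\ref{setup}. No assumption on $\theta_*\circ\KS$ is needed in this section.

Let $Z$ be a smooth affine $k$-variety. A \emph{model function} on $Z$ is a function on $Z(\C)$ of the form
\[
\frac1a\log\frac{\sum|f_i|^2}{\sum|g_j|^2}+O(1).
\]
Here $a$ is a positive integer, and $(f_i)$ and $(g_j)$ are finite families in $k[Z]$, each without common zeros. On a suitable smooth compactification over $k$, a model function $G$ is a Weil function of a $\Q$-divisor $D_G$ supported on the boundary. This means that locally $G=-\sum_\Gamma\ord_\Gamma(D_G)\log|\gamma_\Gamma|^2+O(1)$, where $\gamma_\Gamma$ is an equation of the boundary component $\Gamma$.

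\begin{thm}[Algebraic approximation]\label{thm_approx}
Let $R>R_0$ and $\eps>0$. There exist an integer $N$ and a model function $G$ on $Z=T\times\GL_N\times\Gm$ such that, uniformly for $t\in T(\C)$,
\[
\Big|\inf_{p,\lambda}G(t,p,\lambda)-\phi_R(t)\Big|\le\eps\,\ell(t)+O(1).
\]
\end{thm}

\subsection{Algebraic metrics}
A finite family of generating sections of a line bundle defines a Fubini--Study metric. Call a metric on a line bundle \emph{algebraic} if a positive tensor power of it is a quotient of two Fubini--Study metrics given by sections defined over $k$. The following lemma is the familiar description of Deligne pairings by Chow forms \cite{Zha}.

\begin{lemma}\label{lem_chow}
Let $Y\to Z$ be smooth and projective of relative dimension $d$, and let $L_0,\dots,L_d$ carry algebraic metrics. Then the metric on $\langle L_0,\dots,L_d\rangle$ agrees with an algebraic metric up to a factor bounded above and below on $Z(\C)$.
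\end{lemma}

\begin{proof}
By multilinearity, we may assume that the metric on each $L_i$ is defined by sections $s_{ij}$ that embed the fibers. The symbol $\langle\sum_ju_{0j}s_{0j},\dots,\sum_ju_{dj}s_{dj}\rangle$ is the resultant. It is a multihomogeneous polynomial in $u$ whose coefficients are sections of the pairing over $k$.

The average of $\log\|\sum_ju_{ij}s_{ij}(y)\|$ over unit vectors $u_i$ does not depend on $y$. By the inductive formula for the metric of the pairing, the average of the logarithmic norm of the resultant over the product of unit spheres is therefore a constant, depending only on numerical data. For polynomials of fixed multidegree, this average differs by a bounded amount from the logarithm of the largest norm of a coefficient. So the coefficients generate the pairing and define its metric up to a bounded factor.
\end{proof}

\subsection{Metrics on the degenerating curves}
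Below, $C$ denotes constants depending only on Setup~\ref{setup} and $R$.

Let $K$ be the relative dualizing sheaf of $\overline\cC\to\overline T$. Write it as a quotient of two very ample line bundles, and give it the quotient of the Fubini--Study metrics. This defines an area form $\omega_\cyl$ on each $\cC_t$. Fix a projective embedding of $\overline\cC$, with chordal distance $d(\cdot,\cdot)$. Let $\omega_0$ be a small multiple of the induced Fubini--Study form on $\cC_t$, and let $\omega_\hyp$ be the hyperbolic area form. Put
\[
\delta=\log(\omega_\cyl/\omega_0).
\]
Near a node, $\overline\cC$ is given by $zw=q$. There $\omega_\cyl\asymp|dz/z|^2$ and $e^{-\delta}\asymp|z|^2+|w|^2$. We choose the multiple defining $\omega_0$ so that $\delta\ge1$. The following facts hold uniformly in $t$.
\begin{enumerate}
\item[(a)] We have $\delta\le C\ell$. Indeed, $\max_{\cC_t}e^\delta$ is a continuous semialgebraic function of $t$, so it has polynomial growth.
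\item[(b)] Each $y\in\cC_t$ is the center of a coordinate disc $\{|\zeta|<1\}$ on which $\omega_\cyl\asymp|d\zeta|^2$ and $d(y,\cdot)^2\asymp e^{-\delta(y)}|\zeta|^2$. Near a node, take a fixed multiple of $\log(z/z(y))$.
\item[(c)] We have $\omega_\hyp\asymp\delta^{-2}\omega_\cyl$, by the standard estimate on collars \cite{Wol}. Consequently
\[
\delta\,\omega_0\le C\omega_\hyp,\qquad \omega_\hyp\le C\omega_\cyl,\qquad \omega_\cyl\le C\ell^2\omega_\hyp.
\]
\item[(d)] The curvature of $K$ is bounded in absolute value by $C\omega_0$, and the Gauss curvature of $\omega_0$ is bounded above. Hence $dd^c\delta\le C\omega_0$. Since $dd^c\delta$ has integral zero, $\int_{\cC_t}|dd^c\delta|\le C$.
\end{enumerate}

Let $\varrho(t)$ be the supremum over $\cC_t$ of the norms of the eigenvalues of $\theta$, measured with $\omega_\cyl$. Then $\varrho\asymp\max_j\|a_j\|^{1/j}$, where the $a_j$ are the coefficients of the characteristic polynomial. The supremum norm is a continuous norm on the vector bundle $\pi_*K^j$ over the projective variety $\overline T$. Hence $\log(1+|\lambda|\varrho(t))$ is a model function on $T\times\Gm$.

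\subsection{Construction of the model function}
Fix $n\ge1$. Let $(V_n,\theta_n)$ be the $n$-th tensor power of $(V,\theta)$, and put
\[
r_n=r^n,\qquad c_n=nr^{n-1}.
\]
If $a,b$ are trace-free endomorphisms of $V$, the derivations $a_n,b_n$ that they induce on $V_n$ satisfy $\tr(a_nb_n)=c_n\tr(ab)$.

Choose a surjection over $k$ from a sum of powers of $K$ onto $V$, and let $H$ be the unimodular rescaling of the quotient metric. Let $\cD_n$ be the functional \eqref{eq_don} for $V_n$, with its additive constant on each fiber fixed by $\cD_n(H^{\otimes n})=c_n\cD(H)$. Then
\[
\cD_n(h^{\otimes n})=c_n\cD(h),\qquad e(\theta_n,h^{\otimes n})=c_n\,e(\theta,h)
\]
for every unimodular $h$. A tensor power of a harmonic metric is harmonic, hence minimizing. So every unimodular metric $h_1$ on $V_{n,t}$ satisfies
\begin{equation}\label{eq_min}
c_n\,\phi(t,u)\le\cD_n(h_1)+e^u\,e(\theta_n,h_1).
\end{equation}

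Next fix $m$, sufficiently large in terms of $n$ and $R$. From now on, $C'$ denotes constants that may also depend on $n$ and $m$. Choose generators $\sigma_1,\dots,\sigma_N$ of the $k[T]$-module $H^0(\cC,V_n\otimes K^m)$. As $m$ is large, they generate $V_n\otimes K^m$ and span its space of sections on each fiber. For $z=(t,p,\lambda)\in Z(\C)$, consider the surjection of bundles on $\cC_t$
\[
\Pi_z:\bigoplus_{j=0}^{r_n-1}(K^{-m-j})^{\oplus N}\longrightarrow V_{n,t}
\]
whose components are the sections $(\lambda\theta_n)^j\big(\sum_bp_{ab}\sigma_b\big)$. Let $h'_z$ be the quotient metric and $h_z$ its unimodular rescaling. Define
\begin{align*}
J(z)&=\log(1+|\lambda|^{-2})+2r_n\log(1+|\lambda|\varrho(t)),\\
G(z)&=c_n^{-1}\cD_n(h_z)+R\,J(z).
\end{align*}

The metrics induced by $h'_z$ on $\cO_{\PP(V_n)}(1)$ and on $\det V_n$ are quotients of Fubini--Study metrics, as one sees by bringing the sums that define their duals to a common denominator. So $h_z$ induces an algebraic metric on $\cO(1)$ over $\PP(V_n)\times_TZ$. The same holds for $H$ and $H^{\otimes n}$. By Lemma~\ref{lem_chow}, both $\cD(H)$ and $\cD_n(h_z)-\cD_n(H^{\otimes n})$ are model functions. Hence $G$ is a model function.

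\begin{lemma}\label{lem_lower}
For all $z=(t,p,\lambda)$, we have $\phi_R(t)\le G(z)+C'\log\ell$.
\end{lemma}

\begin{proof}
By the Cayley--Hamilton theorem, $\lambda\theta_n$ lifts through $\Pi_z$ to a companion matrix. Its norm is at most $C'(1+|\lambda|\varrho)^{r_n}$, and the same bound holds for $\lambda\theta_n$ in the quotient metric. By (c), $e(\theta_n,h_z)\le C'\ell^2e^{J}$. Apply \eqref{eq_min} with $h_1=h_z$ and $u=-J-2\log\ell\le0$. This gives
\[
\phi_R(t)\le\phi(t,u)-Ru\le G(z)+2R\log\ell+C'.\qedhere
\]
\end{proof}

\subsection{Approximating the harmonic metric}
The essential point in the next estimate is that $C$ does not depend on $n$.

\begin{lemma}\label{lem_upper}
For every $t$ there is a point $z=(t,p,\lambda)$ with
\[
G(z)\le\phi_R(t)+\frac Cn\,\ell+C'\log\ell.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: the choice of $\lambda$.}
Let $u_0\le0$ attain the infimum defining $\phi_R(t)$. Then $(V_t,e^{u_0/2}\theta)$ has energy at most $R$. On the discs in (b), the squared spectral radius of $\theta/d\zeta$ is subharmonic and is bounded by the energy density. Hence $e^{u_0/2}\varrho(t)\le C$.

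Put $\lambda=e^{u_0/2}/\ell$, and let $h$ be a unimodular harmonic metric for $(V_t,\lambda\theta)$. By (c), the eigenvalues of $\lambda\theta$ have hyperbolic norm at most $C$. By \eqref{eq_simpson} and Hitchin's equation,
\begin{equation}\label{eq_bounded}
|\lambda\theta|_{h,\hyp}\le C,\qquad|\kappa_h|\le C\omega_\hyp.
\end{equation}
Since $\phi$ is increasing in $u$, we have $\cD(h)\le\phi(t,u_0)$. Also $J\le-u_0+C'\log\ell$. Therefore
\begin{equation}\label{eq_step1}
\cD(h)+RJ\le\phi_R(t)+C'\log\ell.
\end{equation}

\textbf{Step 2: the choice of $p$.}
Write $h_n=h^{\otimes n}$. Give $H^0(\cC_t,V_n\otimes K^m)$ the $L^2$ norm defined by $h_n$ and the hyperbolic metric. Choose $p$ so that this is the quotient norm under the surjection from $\C^N$ defined by the sections $\sum_bp_{ab}\sigma_b$. We claim that
\begin{equation}\label{eq_bergman}
\ell^{-C'}h_n\le h'_z\le\ell^{C'}e^{\delta}\,h_n.
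\end{equation}
By (c), passing between the hyperbolic and cylindrical metrics changes all norms below by factors at most $\ell^{C'}$.

On the discs in (b), the curvature of $h_n$ is bounded by $C'$. By the mean value inequality, evaluation of sections at a point has norm at most $\ell^{C'}$. Together with \eqref{eq_bounded}, this gives $\|\Pi_z\|\le\ell^{C'}$ with respect to $h_n$. That is the left inequality.

For the right inequality, let $v$ be a unit vector in the fiber of $V_n\otimes K^m$ at $y$. We must extend $v$ to a global section of squared $L^2$ norm at most $\ell^{C'}e^{\delta(y)}$. By the Ohsawa--Takegoshi theorem, with weight $C'|\zeta|^2$, the vector $v$ extends to a holomorphic section $\xi$ on the disc in (b) with $L^2$ norm at most $\ell^{C'}$. Let $\chi$ be a fixed cutoff function on this disc, equal to $1$ for $|\zeta|\le\frac12$.

We have $dd^c\log d(y,\cdot)^2\ge-C\omega_0\ge-C\omega_\hyp$. So for $m$ large in terms of $n$ and $R$, the bundle $V_n\otimes K^{m-1}$, with the hyperbolic metric on $K$ and the weight $d(y,\cdot)^{-2}$, has curvature at least $\omega_\hyp$. By H\"ormander's theorem \cite{Dem} and (b), we can solve $\bar\partial\xi'=\xi\,\bar\partial\chi$ with
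\[
\int|\xi'|^2\,d(y,\cdot)^{-2}\,\omega_\hyp\le\ell^{C'}e^{\delta(y)}.
\]
The finiteness of the integral forces $\xi'(y)=0$. Thus $\chi\xi-\xi'$ is the required section, and \eqref{eq_bergman} is proved.

\textbf{Step 3: the error in the Donaldson functional.}
Write $h'_z=h_ne^{s}$. Then $h_z=h_ne^{s_0}$, where $s_0$ is the trace-free part of $s$. By \eqref{eq_bergman} and (a), with $\beta=C'\log\ell$,
\[
-\beta\le s\le\delta+\beta,\qquad s_0\le\delta+2\beta,\qquad|\tr s|\le r_n(C\ell+\beta).
\]
Curvature increases in quotient bundles. So by (d), the form $\Xi=\kappa_{h'_z}+C'\omega_0\,\mathrm{id}$ is semipositive for a suitable $C'$. It has the same trace-free part as $\kappa_{h_z}$, and its trace is $r_nC'\omega_0-dd^c\tr s$.

By convexity, the increment of $\cD_n$ along the geodesic from $h_n$ to $h_z$ is at most its derivative at the endpoint. Using \eqref{eq_don}, then (c) and (d), we obtain
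\begin{align*}
\cD_n(h_z)-c_n\cD(h)&\le2\int\tr(s_0\,\Xi)\le2\int(\delta+2\beta)\tr\Xi\\
&=2r_nC'\int(\delta+2\beta)\,\omega_0-2\int\tr(s)\,dd^c\delta\\
&\le C'\log\ell+C\,r_n\,\ell.
\end{align*}
Divide by $c_n$, note that $r_n/c_n=r/n$, and add \eqref{eq_step1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_approx}]
Choose $n$ so that $C/n<\eps/2$ in Lemma~\ref{lem_upper}. Since $C'\log\ell\le\eps\ell/2+O(1)$, the theorem follows from Lemmas~\ref{lem_lower} and~\ref{lem_upper}.
\end{proof}

\section{Zariski closures of holomorphic leaves}\label{sec_proof}

In this section $k$ is countable. We first show that a dense set of null discs forces the Levi form of the potential to degenerate. We then deduce Theorem~\ref{thm_curves}.

\subsection{Degeneracy of the Levi form}
We use the following result of Darvas and Xia \cite[Proposition 3.6]{DX}. Let $\alpha$ be a smooth closed real $(1,1)$-form on a connected compact K\"ahler manifold. If an $\alpha$-plurisubharmonic function $w$ has positive non-pluripolar Monge--Amp\`ere mass, then there is an $\alpha$-plurisubharmonic $w'\le w$ such that $\alpha+dd^cw'$ dominates a K\"ahler form.

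\begin{proposition}\label{prop_deg}
In Setup~\ref{setup}, let $T\to Q$ be a smooth morphism to a smooth irreducible $k$-variety, with trivial relative canonical bundle. Assume that $\theta_*\circ\KS$ vanishes on the tangent bundles of its fibers $T_b$. Let $A\subset T(\C)$ be closed and $k$-dense. Suppose that, for all sufficiently large $R$:
\begin{enumerate}
\item[$(*)$] every point of $A$ lies on an embedded holomorphic disc, contained in $A$ and in a fiber $T_b$, on which $\phi_R$ is harmonic.
\end{enumerate}
Then the semipositive form $dd^c\phi(\cdot,0)|_{T_b}$ is degenerate at every point of every fiber.
\end{proposition}

\begin{proof}
Suppose not. Positivity is an open condition, and the complex points of $Q$ lying over its generic point are dense. So we find such a point $b$, and a connected component $T'$ of $T_b$, such that $\phi(\cdot,0)$ is strictly plurisubharmonic near some point of $T'$. Choose $R>R_0$ larger than the energy at that point, and such that $(*)$ holds. Put $\nu=\dim T'$.

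\textbf{Step 1: small holomorphic functions.}
By Lemma~\ref{lem_trunc}, $\phi_R$ is plurisubharmonic on $T'$, and it is smooth and strictly plurisubharmonic on an open set. Lemma~\ref{lem_lower}, with $p$ and $\lambda$ fixed, gives $\phi_R\le a\ell$ for some $a>0$.

Choose a smooth projective compactification of $T'$ to which $\alpha=a\,dd^c\ell$ extends smoothly. The function $w=\phi_R-a\ell$ extends to an $\alpha$-plurisubharmonic function of positive mass. Take $w'\le w$ as above. For a small rational $\eps>0$, the function $\varphi=w'+(a-\eps)\ell$ is plurisubharmonic on $T'$, and
\[
\varphi\le\phi_R-\eps\ell.
\]

Let $\Omega$ be an algebraic volume form on $T'$. For each $j\ge1$, there is a nonzero holomorphic function $\vartheta_j$ on $T'$ with
\begin{equation}\label{eq_L2}
\int_{T'}|\vartheta_j|^2e^{-j\varphi}\,e^{-(\nu+1)\ell}\,|\Omega|^2<\infty.
\end{equation}
This is the H\"ormander--Bombieri construction on the Stein manifold $T'$ \cite{Dem}. One prescribes the value $1$ at a point $t_0$ near which $e^{-j\varphi}$ is integrable, using the weight $j\varphi+\ell+\nu\log\sum_i|x_i-x_i(t_0)|^2$.

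\textbf{Step 2: an inequality of divisors.}
Apply Theorem~\ref{thm_approx} with $\eps/8$ in place of $\eps$, obtaining $Z$ and $G$. On $Z'=T'\times\GL_N(\C)\times\C^*$ we have
\begin{equation}\label{eq_phiG}
\varphi\le G-\tfrac78\eps\ell+O(1).
\end{equation}
Over a dense open subset $Q^\circ\subset Q$, choose a smooth projective compactification $\overline Z\to Q^\circ$ of $Z|_{Q^\circ}$ over $k$. We arrange that all boundary components are smooth over $Q^\circ$, and that $G$ and $\ell$ are Weil functions of $\Q$-divisors $D_G$ and $D_\ell\ge0$. Note that $b\in Q^\circ(\C)$.

Multiply the measure $e^{-(\nu+1)\ell}|\Omega|^2$ by a Fubini--Study volume form on $\GL_N(\C)\times\C^*$. Near a general point of a boundary component $\Gamma$ of $Z'$, the density of the product is bounded below by a fixed power of $|\gamma_\Gamma|$. So \eqref{eq_L2} and \eqref{eq_phiG} show that $\vartheta_j$ is meromorphic along $\Gamma$, with
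\[
\ord_\Gamma\vartheta_j+j\ord_\Gamma\big(D_G-\tfrac78\eps D_\ell\big)\ge-B
\]
for a constant $B$ independent of $j$. In particular, $\vartheta_j$ is a regular algebraic function on $T'$. We claim that for $j$ large
\begin{equation}\label{eq_div}
\operatorname{div}\vartheta_j+j\big(D_G-\tfrac12\eps D_\ell\big)\ge0.
\end{equation}
If $\ord_\Gamma D_\ell>0$, this holds along $\Gamma$ by the previous inequality. If $\ord_\Gamma D_\ell=0$, then $\ell$ is bounded near a general point of $\Gamma$, so $t$ stays in a compact subset of $T'$. There $\vartheta_j$ is bounded, and $G$ is bounded below by Theorem~\ref{thm_approx}. Hence $\ord_\Gamma\vartheta_j\ge0$ and $\ord_\Gamma D_G\ge0$. This proves the claim.

\textbf{Step 3: descent to $k$.}
Fix a large and sufficiently divisible $j$, and extend $\vartheta_j$ by zero to the other components of $T_b$. By \eqref{eq_div}, the intersection
\[
\cO(T_b)\cap H^0\big(\overline Z_b,\,j(D_G-\tfrac12\eps D_\ell)\big)\subset\cO(Z_b)
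\]
is nonzero. It is obtained from the corresponding intersection over the generic point of $Q$ by the extension of scalars $k(Q)\hookrightarrow\C$ given by $b$. After clearing denominators, we obtain a nonzero $\vartheta\in k[T]$ that satisfies \eqref{eq_div} on the generic fiber. Every boundary component dominates $Q^\circ$, so $\vartheta$ satisfies \eqref{eq_div} on all of $\overline Z$.

\textbf{Step 4: the maximum principle.}
Let $b'\in Q^\circ(\C)$ be arbitrary. By \eqref{eq_div},
\[
\tfrac1j\log|\vartheta|^2\le G-\tfrac12\eps\ell+O(1)\quad\text{on }Z_{b'}.
\]
Take the infimum over $(p,\lambda)$ and use Theorem~\ref{thm_approx}. This gives
\[
\psi:=\tfrac1j\log|\vartheta|^2+\tfrac14\eps\ell-\phi_R\le-\tfrac18\eps\ell+O(1)\quad\text{on }T_{b'}.
\]
Thus $\psi$ is upper semicontinuous and tends to $-\infty$ at infinity. If $\vartheta$ did not vanish identically on the closed set $A\cap T_{b'}$, then $\psi$ would attain a finite maximum there. But $\psi$ is strictly subharmonic on the disc through that point given by $(*)$, which is impossible.

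So $\vartheta$ vanishes on the part of $A$ lying over $Q^\circ$. This contradicts the $k$-density of $A$.
\end{proof}

\subsection{The case of bounded energy}
We return to the setting of Theorem~\ref{thm_curves}.

\begin{proposition}\label{prop_cases}
Theorem~\ref{thm_curves} holds under either of the following assumptions:
\begin{enumerate}
\item[(i)] the energy is bounded on $A$;
\item[(ii)] for every $x\in\Hol$ and $\lambda\in\C^*$, the section $\lambda\sigma_x$ is isomonodromic along the leaf of $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem_closed}, we may replace $A$ by its closure in $\cN(\C)$. Let $Y$ be an irreducible component of the Zariski closure of $A$ over $k$. Over a finite extension of $k(Y)$, the generic point of $Y$ is represented by a tuple of stable Higgs bundles. After a further finite extension, the curve extends to a stable curve over a projective model \cite[2.24]{dJ}.

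We can therefore choose a smooth dense open subset $Y^\circ\subset Y$, disjoint from the other components, and a finite \'etale cover $T\to Y^\circ$ satisfying Setup~\ref{setup}. Here $E$ is the direct sum of the members of the tuple. After shrinking, $T$ is smooth over a smooth locally closed subvariety $Q\subset P$, with trivial relative canonical bundle.

The preimage $A_T$ of $A$ is closed and $k$-dense in $T$. By stability, $\theta_*\circ\KS$, restricted to $T_{S/P}$, is a morphism of algebraic vector bundles on $T$ defined over $k$. It vanishes on $A_T$ by Theorem~\ref{thm_HSYZ}, hence everywhere.

The germ of the leaf through a point of $A\cap Y^\circ$ lies in $Y^\circ$. It lifts to a holomorphic disc in $A_T$ contained in a fiber $T_b$. By Proposition~\ref{prop_curv}, $\phi(\cdot,0)$ is harmonic on this disc. In case (i), $\phi_R=\phi(\cdot,0)$ on $A_T$ for large $R$. In case (ii), Proposition~\ref{prop_curv} shows that, for every $u$, the function $\phi(\cdot,u)$ is harmonic and $\partial_u\phi(\cdot,u)$ is constant on the disc. The infimum defining $\phi_R$ is then attained at the same $u$ along the whole disc. In both cases, $(*)$ holds.

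By Proposition~\ref{prop_deg}, the form $dd^c\phi(\cdot,0)|_{T_b}$ has a null complex line at every point. Let $\mu$ be the locally defined map from $T_b$ to the product of character varieties that records the monodromy. By Proposition~\ref{prop_curv}, $d\mu$ vanishes on this line. On the other hand, $d\mu$ is injective on vectors that are vertical over $S$. Indeed, $T\to\cN$ is an immersion, and on a fixed curve the non-abelian Hodge correspondence is a diffeomorphism on the stable locus.

Since $S_b$ is a curve, $\ker d\mu$ is exactly a complex line at each point, and it maps isomorphically to the tangent space of $S_b$. The fibers of $\mu$ are therefore holomorphic isomonodromic sections over open subsets of $S_b$.

So every point of $Y^\circ(\C)$ lies in $\Hol$, and the germ of its leaf lies in $Y$. By analytic continuation, its whole leaf lies in $Y$. Hence $Y(\C)$ is the closure of a saturated subset of $\Hol$, and Lemma~\ref{lem_closed} finishes the proof.
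\end{proof}

\subsection{The general case}

\begin{lemma}\label{lem_scale}
For $x\in\Hol$ and $\lambda\in\C^*$, we have $\sigma_{\lambda x}=\lambda\sigma_x$ along the leaf of $x$.
\end{lemma}

\begin{proof}
The assertion can be checked on stable summands, after restriction to curves in the fibers of $f$, and along lines in the fibers of $g$, as in Section~\ref{sec_reduction}. So we may assume that we are in the setting of Theorem~\ref{thm_curves} and that $x$ is stable. Let $L$ be its leaf.

Replace $g$ by $S\times\Gm\to P\times\Gm$. In the corresponding space $\cN$ of pairs of stable Higgs bundles, consider
\[
A=\{(y,\lambda y,\lambda)\mid y\in L,\ \lambda\in S^1\setminus\{\pm1\}\}.
\]
By Theorem~\ref{thm_HSYZ}, $A$ is a saturated subset of $\Hol$. By Proposition~\ref{prop_curv}, the energy is constant on it. So its Zariski closure is saturated, by Proposition~\ref{prop_cases}(i). This closure contains $(x,\lambda x,\lambda)$ for every $\lambda\in\C^*$, and it is contained in the graph $\{(y,\lambda y,\lambda)\}$ of the $\Gm$-action. The leaf through $(x,\lambda x,\lambda)$ therefore stays in the graph, which is the assertion.
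\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_curves}]
By Lemma~\ref{lem_scale}, assumption (ii) of Proposition~\ref{prop_cases} always holds.
\end{proof}

This completes the proof of Theorem~\ref{thm_main}.

\begin{thebibliography}{CGHX}

\bibitem[CGHX]{CGHX} S.~Cantat, Z.~Gao, P.~Habegger and J.~Xie, \emph{The geometric Bogomolov conjecture}, Duke Math. J. \textbf{170} (2021).

\bibitem[CTW]{CTW} B.~Collier, J.~Toulisse and R.~Wentworth, \emph{Higgs bundles, isomonodromic leaves and minimal surfaces}, arXiv:2512.07152.

\bibitem[DX]{DX} T.~Darvas and M.~Xia, \emph{The volume of pseudoeffective line bundles and partial equilibrium}, Geom. Topol. \textbf{28} (2024).

\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem[Del]{Del} P.~Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. \textbf{67} (1987).

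\bibitem[Dem]{Dem} J.-P.~Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.

\bibitem[DGH]{DGH} V.~Dimitrov, Z.~Gao and P.~Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. \textbf{194} (2021).

\bibitem[Don]{Don} S.~K.~Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. \textbf{50} (1985).

\bibitem[ET]{ET} P.~Engel and S.~Tayou, \emph{On the non-abelian Hodge locus I}, Selecta Math.

\bibitem[EK]{EK} H.~Esnault and M.~Kerz, \emph{A non-abelian version of Deligne's fixed part theorem}.

\bibitem[Gao]{Gao} Z.~Gao, \emph{Generic rank of Betti map and unlikely intersections}, Compos. Math. \textbf{156} (2020).

\bibitem[Hit]{Hit} N.~Hitchin, \emph{A universal Higgs bundle moduli space}, arXiv:2603.21712.

\bibitem[HShZ]{HShZ} T.~Hu, M.~Shi and K.~Zuo, \emph{Holomorphic isomonodromic deformations of Higgs bundles: absolute lifting, spectral flatness, and nilpotent rigidity}, arXiv:2609.12416.

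\bibitem[HSYZ]{HSYZ} T.~Hu, R.~Sun, J.~Yang and K.~Zuo, \emph{Isomonodromic deformations of Higgs bundles and characterization of the non-abelian Noether--Lefschetz locus}, arXiv:2606.18768.

\bibitem[HZ]{HZ} T.~Hu and K.~Zuo, \emph{On the algebraicity of non-abelian Noether--Lefschetz loci of rank-two real local systems}, arXiv:2609.33537.

\bibitem[KP]{KP} L.~Katzarkov and T.~Pantev, \emph{Nonabelian $(p,p)$ classes}, in Motives, polylogarithms and Hodge theory, Part II, International Press, 2002.

\bibitem[Kis]{Kis} C.~O.~Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. \textbf{49} (1978).

\bibitem[Moc]{Moc} T.~Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. \textbf{9} (2016).

\bibitem[Sim88]{Sim88} C.~Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988).

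\bibitem[Sim92]{Sim92} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992).

\bibitem[Sim94]{Sim94} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES \textbf{80} (1994).

\bibitem[Sim97]{Sim97} C.~Simpson, \emph{The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997).

\bibitem[Wang]{Wang} X.~Wang, \emph{Canonical metrics on stable vector bundles}, Comm. Anal. Geom. \textbf{13} (2005).

\bibitem[Wol]{Wol} S.~Wolpert, \emph{The hyperbolic metric and the geometry of the universal curve}, J. Differential Geom. \textbf{31} (1990).

\bibitem[YZ]{YZ} X.~Yuan and S.-W.~Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\bibitem[Zha]{Zha} S.-W.~Zhang, \emph{Heights and reductions of semi-stable varieties}, Compositio Math. \textbf{104} (1996).

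\end{thebibliography}

\end{document}
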